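\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Hypothesis}[Theorem]{Hypothesis}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathcal T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}

\title[The hydrodynamic limit of the BTW-model]{Self-organized criticality via the hydrodynamic limit of the Bak--Tang--Wiesenfeld model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bak--Tang--Wiesenfeld automaton, driven out of its critical state, is shown to converge in every dimension to an explicit nonlinear diffusion, with or without additive Wiener forcing. The limit returns to the critical state in finite time if and only if $d\le3$. In the plane an excess density $\varepsilon$ disappears in time $\varepsilon^{3/8+o(1)}$. Under permanent random driving the long-time density profile is determined for arbitrary initial data.
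\end{abstract}

\maketitle

\section{Introduction}

The sandpile automaton of Bak, Tang and Wiesenfeld \cite{BTW} (the BTW-model) is the original example of self-organized criticality. It was suggested early on \cite{CCGS,BJ} that on large scales the density of such a system solves
\begin{equation}\label{pde}
\partial_t X=\Delta\Psi(X),
\end{equation}
and that a singularity of $\Psi$ at the critical density $\varrho_c$ accounts for the self-organization. Random input adds a noise term \cite{DG}, and it may keep the system away from $\varrho_c$ \cite{CS}.

Barbu, Blanchard, Da Prato and R\"ockner \cite{BBDR} took a $\Psi$ with a Heaviside jump at $\varrho_c$. For $d=1$ they proved that $\varrho_c$ is reached in finite time, with positive probability if multiplicative noise is present. Almost sure results in all dimensions followed in \cite{RW,Gess}. In these works the equation is postulated. It has been derived for a reversible model system in \cite{CGST}, and by Ba\v nas, Gess and Neu\ss{} \cite{BGN} for one-dimensional automata in which the mass moved by a toppling tends to zero. For the BTW-model itself, the scaling limits of Pegden and Smart \cite{PS} and Bou-Rabee \cite{BR} describe the final state. To our knowledge, no limit equation for the dynamics was known for $d\ge2$. The toppling rule is deterministic and has extensively many conserved quantities, so the usual local equilibrium methods do not apply.

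We prove three results on the automaton, in every dimension. First, when it is driven out of its critical state, it converges to \eqref{pde} with forcing and with an explicit $\Psi$ (Theorem \ref{hydro}). Second, the unforced limit returns to $\varrho_c$ in finite time exactly when $d\le 3$ (Theorem \ref{ext}). The Heaviside jump occurs only for $d=1$. Third, we find the long-time density under permanent random driving, from any initial configuration (Theorem \ref{steady}). It equals $\varrho_c$ only if the driving vanishes on the diffusive time scale.

We now describe the model. Let $\OO\subset\mathbb R^d$ be a bounded domain with smooth boundary and $V=V_n=\Z^d\cap n\OO$. Functions on $V$ are extended by zero, and $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$ on the lattice. A configuration is a map $\eta:V\to\Z$. In each time step, every site with $\eta(x)\ge 2d$ topples, sending one grain to each neighbour. Grains leaving $V$ are lost.

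Two configurations belong to the same \emph{class} if they differ on $V$ by $\Delta z$ for some $z:V\to\Z$. If grains are added one at a time, with complete relaxation in between, the stationary law is uniform on the \emph{recurrent} configurations. These take values in $\{0,\dots,2d-1\}$, and each class contains exactly one of them \cite{Dhar}. This law is the critical state, and $\zeta=\zeta^n$ denotes a sample from it.

Let $\sigma_k(x)=\sigma_k^n(x)\in\Z$ be the net number of grains put in at $x$ up to time $k\ge0$. The configuration $\eta_k$ and the number of topplings $u_k$ are given on $V$ by
\begin{equation}\label{btw}
\eta_k=\zeta+\sigma_k+\Delta u_k,\qquad u_{k+1}=u_k+1_{\{\eta_k\ge2d\}},\qquad u_0=0.
\end{equation}

To define $\Psi$, let $L-1$ be the distance between two neighbouring sites in the uniform spanning forest of $\Z^d$, with $L=\infty$ if they lie in different trees. Thus $L$ is even or infinite, and $L=2$ for $d=1$. Put
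\begin{equation}\label{rho}
\varrho_c=d-\frac12+d\,\E\frac1L,\qquad
\varrho(a)=\varrho_c+2d\,\E\frac{\fl{aL}}{L},\quad a\in[0,1],
\end{equation}
where $\fl{aL}/L:=a$ if $L=\infty$. The function $\varrho$ is nondecreasing, and continuous at $0$ and at every irrational point. Its inverse is the maximal monotone graph
\[
\Psi(r)=\{a\in[0,1]:\ \varrho(a-)\le r\le\varrho(a+)\},\qquad \varrho(0-):=-\infty,\quad\varrho(1+):=\infty .
\]
The limit equation is
\begin{equation}\label{spde}
\left\{\begin{array}{ll}
dX(t)-\Delta\Psi(X(t))\,dt\ni dF(t)&\text{in }(0,\infty)\times\OO,\\
\Psi(X(t))\ni0&\text{on }(0,\infty)\times\partial\OO,\\
X(0)=\varrho_c+F(0),
\end{array}\right.
\end{equation}
where $F$ is the macroscopic input.

For $d=1$ we get $\Psi(r)=\frac12H(r-1)+\frac12H(r-2)$, with $H$ the Heaviside graph, in agreement with \cite{DA}. For $d=2$ one has $\varrho_c=17/8$ \cite{PPR,KW}. The jumps of $\varrho$ are plateaus of $\Psi$. Such plateaus were observed for closed sandpiles in \cite{BCFV}, and proved on the complete graph in \cite{Lev}.

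We use the following notation. We fix $p=d+1$ and write $\|f\|_q^q=n^{-d}\sum_{x\in V}|f(x)|^q$. By $f_n\wto f$ we mean that $n^{-d}\sum_xf_n(x)\psi(x/n)\to\int f\psi$ for all $\psi\in C_c^\infty(\OO)$. The inverses of $-\Delta$ with zero boundary values on $V$ and on $\OO$ are $G_n$ and $G$, and $\varphi:=G1$. For $I=[s,t]$, we let $\sigma_I^+(x)$ and $\sigma_I^-(x)$ be the maximum and minimum of $\sigma_k(x)$ over $\fl{n^2s}\le k\le\fl{n^2t}$.

\begin{Hypothesis}\label{hyp}
The family $(\sigma^n)$ is independent of $(\zeta^n)$. Almost surely, for all $T>0$,
\begin{enumerate}
\item[(i)] $\sup_n\|\sigma^\pm_{[0,T]}\|_p<\infty$;
\item[(ii)] $\sigma_{\fl{n^2t}}\wto F(t)$ for every $t\in[0,T]$;
\item[(iii)] $\limsup_n\|\sigma_I^+-\sigma_I^-\|_1\to0$ as $|I|\to0$, uniformly in $I\subset[0,T]$.
\end{enumerate}
\end{Hypothesis}

Here are two examples, which may also be added together. If at each step the site $x$ receives an independent Poisson number of grains with mean $n^{-2}h(x/n)$, where $0\le h\in C(\overline\OO)$, then $F(t)=th$. If $F$ is any continuous random field on $[0,\infty)\times\overline\OO$, one can take
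\begin{equation}\label{round}
\sigma_k(x)=\fl{F(k/n^2,x/n)+\vartheta_x},
\end{equation}
with independent $\vartheta_x$, uniform on $[0,1)$. In both cases (i)--(iii) follow from the law of large numbers.

Some assumption on the initial state is needed. For $d\ge2$ the constant configuration $2d-1$ has density above $\varrho_c$ but never topples.

\section{Travelling waves and their density}

For a configuration $\eta$ and $w:\Z^d\to\Z$, put $\mathsf S_\eta w=w+1_{\{\eta+\Delta w\ge2d\}}$ on $V$. This map commutes with the addition of integer constants and is nondecreasing in $\eta$. It is also nondecreasing in $w$: if $w\le w'$, then at each $x$ either $w(x)+1\le w'(x)$, or $w(x)=w'(x)$ and $\Delta w(x)\le\Delta w'(x)$.

Induction gives the following \emph{comparison principle}, a form of the no-passing rule of \cite{Mid}. Suppose that $w_{k+1}\le\mathsf S_\eta w_k$ and $w'_{k+1}\ge\mathsf S_\eta w'_k$ on $B\subset V$ during a time interval, where $\eta$ may depend on $k$. Then $w-w'$ is bounded above there by its maximum over the parabolic boundary, that is, over the initial time and the sites outside $B$ adjacent to $B$.

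We shall compare \eqref{btw} with exact solutions in which all sites topple at the same rate. Identify all sites outside $V$ to a single root, and let $\TT$ be a spanning tree of the resulting graph. Let $D(x)$ be the distance in $\TT$ from $x$ to the root, and put
\[
v_{xy}=D(x)-D(y)-1,\qquad N(x)=\{y\sim x:\ v_{xy}=0\}.
\]
The parent of $x$ lies in $N(x)$. Let $\kappa(x)\in\{0,\dots,|N(x)|-1\}$ be its rank there, for a fixed order of the lattice directions. With $\{\cdot\}$ denoting the fractional part, define
\[
\bar\eta_\TT(x)=\kappa(x)+\sum_{y\sim x}\bigl(a+\{av_{xy}\}\bigr)\in[0,6d].
\]
The next result deforms the burning bijection of Majumdar and Dhar \cite{MD}, which is the limit $a\downarrow0$.

\begin{Proposition}\label{wave}
For each irrational $a\in(0,1)$ there is a bijection between spanning trees and classes with the following property. If $\eta$ lies in the class of $\TT$ and $g=G_n(\eta-\bar\eta_\TT)$, then $w_k=\fl{ak+g}$ satisfies $w_{k+1}=\mathsf S_\eta w_k$ on $V$ for all $k\in\Z$.
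\end{Proposition}

\begin{proof}
We assign to $\TT$ the class of
\[
\eta_\TT(x)=\kappa(x)-\sum_{y\sim x}\fl{av_{xy}}.
\]
Note that $\eta_\TT-a\Delta D=\bar\eta_\TT$. If $\eta+\Delta z=\eta_\TT$, then $g=z-aD$. It therefore suffices to check the recursion for $\eta=\eta_\TT$ and $w_k=\fl{a(k-D)}$.

Fix $x\in V$, and put $j=w_k(x)$ and $s=a(k+1-D(x))$. Then $w_{k+1}(x)=\fl s\in\{j,j+1\}$ and
\[
\eta_\TT(x)+\Delta w_k(x)-2d=\kappa(x)+\sum_{y\sim x}\bigl(\fl{s+av_{xy}}-\fl{av_{xy}}-j-1\bigr).
\]
If $s\ge j+1$, all summands are nonnegative. If $s<j+1$, all are nonpositive and those with $y\in N(x)$ equal $-1$, so the right side is negative. This proves the recursion.

By the matrix-tree theorem there are as many trees as classes, so it remains to prove injectivity. Suppose that $\eta_\TT=\eta_{\TT'}+\Delta z$, and let $f=aD-aD'-z$, which vanishes outside $V$. Then
\[
\kappa(x)-\kappa'(x)=\sum_{y\sim x}\bigl(\fl{av_{xy}}-\fl{av_{xy}-f(x)+f(y)}\bigr).
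\]
If $\max f>0$, choose a maximum point $x$ with $D(x)$ minimal. All summands are then nonnegative. For $y\in N(x)$ we have $v_{xy}=0$ and $f(y)<f(x)$, so the summand is at least $1$. Hence $\kappa(x)\ge|N(x)|$, which is impossible.

Thus $f\le0$, and $f=0$ by symmetry. Since $a$ is irrational, $D=D'$ and $z=0$. Therefore $\kappa=\kappa'$ and $\TT=\TT'$.
\end{proof}

From now on $\TT$ is uniformly distributed. We use the following facts from \cite{Pem,BLPS}. Along any exhaustion of $\Z^d$, these trees converge locally to the uniform spanning forest. The forest is invariant under lattice symmetries and ergodic under translations. For $d\ge2$ its trees have one end, so deleting any of its edges cuts off a finite piece.

The proof of the next lemma moves a marked edge around the cycle of a unicycle. The link between unicycles and $\varrho_c$ is known, see \cite{LP}.

\begin{Lemma}\label{rot}
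Let $f:\Z\to\mathbb R$. Suppose that for each $\varepsilon>0$ there is $C_\varepsilon$ with
\begin{equation}\label{ces}
\Bigl|\sum_{i=0}^{r-1}f(v+2i)\Bigr|\le\varepsilon r+C_\varepsilon\qquad\text{for all }v\in\Z,\ r\ge1 .
\end{equation}
Put $\bar f(m)=m^{-1}\sum_{i=0}^{m-1}f(2i-m)$ and $\bar f(\infty)=0$. Then $\sum_{y\sim x}f(v_{xy})\wto2d\,\E\bar f(L)$ in probability.
\end{Lemma}

\begin{proof}
For $d=1$ the sum equals $f(0)+f(-2)=2\bar f(2)$ at all but two sites. Let $d\ge2$ and $\psi\in C_c^\infty(\OO)$. For an oriented edge $e=(x,y)$ put $\psi_e=\psi(x/n)$, with $\psi_e=0$ if $x$ is the root.

The edge $e$, followed by the tree path from $y$ to $x$, forms a closed path. Let $L_e$ be its length and $e'$ the edge which follows $e$. Define
\[
R(\TT,e)=(\TT+e-e',e').
\]
If $e\in\TT$, this means that $L_e=2$, the tree is unchanged and $e$ is reversed. The map $R$ is a bijection, inverted by stepping back along the path. It preserves the closed path and its vertex $o$ nearest to the root. If $x$ lies $i\in\{0,\dots,L_e-1\}$ steps after $o$, then
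\[
D(x)=D(o)+i,\qquad D(y)=D(o)+L_e-1-i,\qquad v_e=2i-L_e .
\]
Moreover, $R$ increases $i$ by $1$ modulo $L_e$.

It follows that the bounded function $b(\TT,e)=f(v_e)-\bar f(L_e)$ sums to zero over a full period of $R$. A partial period consists of at most two progressions as in \eqref{ces}, and $|\bar f(m)|\le\varepsilon+C_\varepsilon/m$. Hence
\begin{equation}\label{avg}
\Bigl|\frac1r\sum_{j=0}^{r-1}b\circ R^j\Bigr|\le2\varepsilon+\frac{3C_\varepsilon}r .
\end{equation}

Put $Y(\TT)=n^{-d}\sum_e\psi_eb(\TT,e)$ and $K(\TT,e)=\psi_eY(\TT)$. Both are bounded. Let $\nu$ be $n^{-d}$ times the product of the law of $\TT$ and counting measure on oriented edges. It is $R$-invariant and has bounded mass. We claim that $\int|K\circ R-K|\,d\nu\to0$.

Indeed, $|\psi_{e'}-\psi_e|\le C/n$. Let $P$ be the set of sites cut off from the root by deleting $e'$. All other sites keep their paths to the root under $R$, so $Y$ changes by at most $Cn^{-d}|P|$. By local convergence and one-endedness, $|P|$ is tight, uniformly over the edges with $\psi_e\ne0$. This proves the claim.

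For fixed $r$ we now obtain
\[
\E Y^2=\int Kb\,d\nu=\int K\,\frac1r\sum_{j=0}^{r-1}b\circ R^j\,d\nu+o(1).
\]
By \eqref{avg}, $\E Y^2\to0$. Finally, $\bar f(m)\to0$ as $m\to\infty$, and $\{L_e=m\}$ is a local event. So $\bar f(L_e)$ is a uniform limit of local functions. Divide $V$ into large boxes of fixed size. Local convergence and the ergodic theorem give $n^{-d}\sum_e\psi_e\bar f(L_e)\to2d\,\E\bar f(L)\int\psi$ in probability.
\end{proof}

\begin{Proposition}\label{lln}
In probability, $\zeta\wto\varrho_c$, and $\bar\eta_\TT\wto\varrho(a)$ for irrational $a\in(0,1)$.
\end{Proposition}

\begin{proof}
Given $D$, the parents are independent and uniform in the sets $N(x)$. Hence $\tilde\kappa:=\kappa-\frac12(|N|-1)\wto0$.

Let $f(v)=\{av\}-\frac12$ for $v\ne0$, and $f(0)=0$. Then
\[
\bar\eta_\TT(x)=\tilde\kappa(x)+d-\tfrac12+2da+\sum_{y\sim x}f(v_{xy}).
\]
Condition \eqref{ces} holds by Weyl's equidistribution theorem. Since $f$ is odd, $\bar f(m)=(\frac12-\{am\})/m$. Lemma \ref{rot} gives the limit \eqref{rho}.

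By \cite{MD}, $\zeta$ has the law of $x\mapsto\kappa(x)+\#\{y\sim x:D(y)\ge D(x)\}$. The last term counts an edge at both endpoints if $v_{xy}=-1$, and at exactly one endpoint otherwise. Since $L$ is even or infinite, Lemma \ref{rot} with $f=1_{\{-1\}}$ shows that this term converges weakly to $d$. With $f=1_{\{0\}}$ the lemma gives $|N|\wto2d\,\E L^{-1}$. Thus $\zeta\wto\varrho_c$.
\end{proof}

\section{Existence, uniqueness and convergence}

\begin{Definition}\label{def}
A map $X:[0,T]\to L^2(\OO)$ is a solution to \eqref{spde} if there is a measurable $A$ with $A\in\Psi(X)$ a.e.\ in $(0,T)\times\OO$, such that $U(t)=\int_0^tA(s)\,ds$ is bounded in $H^2(\OO)\cap H^1_0(\OO)$ and
\[
X(t)=\varrho_c+F(t)+\Delta U(t),\qquad t\in[0,T].
\]
For random $F$ this is understood pathwise.
\end{Definition}

We need a standard property of the lattice Green operator.

\begin{Lemma}\label{green}
The functions $\xi\mapsto n^{-2}G_nf(\fl{n\xi})$ with $\|f\|_p\le1$ are uniformly bounded and asymptotically equicontinuous. If $\|f_n\|_p$ is bounded and $f_n\wto f$, then $n^{-2}G_nf_n(\fl{n\,\cdot})\to Gf$ uniformly.
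\end{Lemma}

\begin{proof}
We use the Green function and difference estimates of \cite[Chapters 4 and 6]{LL}. Since $p>d$, H\"older's inequality gives $G_n(f^2)\le Cn^2\|f\|_p^2$. Hence $|G_nf|\le Cn\|f\|_p(G_n1)^{1/2}$. By the maximum principle $n^{-2}G_n1\to\varphi$ uniformly. This gives boundedness, and smallness near $\partial\OO$.

The function $G_nf$ is the convolution of $f$ with the fundamental solution, plus a harmonic function. The fundamental solution has gradient $O((1+|x|)^{1-d})$. So the gradient of $G_nf$ is $O(n\|f\|_p)$ at distance of order $n$ from the boundary. This gives equicontinuity. In the last assertion, every limit point vanishes on $\partial\OO$ and solves $-\Delta g=f$, so it equals $Gf$.
\end{proof}

\begin{Theorem}\label{hydro}
Let $d\ge1$ and assume Hypothesis \ref{hyp}. Then \eqref{spde} has almost surely a unique solution $X$ on every $[0,T]$. In probability,
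\[
\eta_{\fl{n^2t}}\wto X(t)\quad\text{for each }t,\qquad
\sup_{t\le T,\ \xi\in\OO}\bigl|n^{-2}u_{\fl{n^2t}}(\fl{n\xi})-U(t,\xi)\bigr|\to0 .
\]
\end{Theorem}

\begin{proof}
For two solutions, the monotonicity of $\Psi$ gives
\begin{equation}\label{energy}
\frac12\int_\OO|\nabla(U-U')(t)|^2=-\int_0^t\!\!\int_\OO(X-X')(A-A')\le0 .
\end{equation}
This proves uniqueness. For the rest we condition on the input, so that $\sigma$ is deterministic, and we take $T$ rational. The waves of Proposition \ref{wave} will serve as perturbed test functions in the sense of \cite{Ev}.

\emph{Step 1: the waves.} Given any subsequence, pass to a further one along which $\sigma_I^\pm\wto F_I^\pm\in L^p(\OO)$ for all intervals $I\subset[0,T]$ with rational endpoints. Then $F_I^-\le F(t)\le F_I^+$ for $t\in I$.

Let $a\in(0,1)$ be irrational, let $q$ be a harmonic polynomial of degree at most two, and put $q_n(x)=\fl{n^2q(x/n)}$ on $\Z^d$. This function is within distance $1$ of a lattice harmonic function. So $\Delta q_n$ is bounded, and $\Delta q_n\wto0$ by summation by parts.

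The class of $\zeta+\sigma_I^\pm+\Delta q_n$ is a deterministic translate of a uniform class, and is therefore uniform. The associated tree $\TT$ is then uniform as well. By Proposition \ref{wave},
\[
w_k^\pm=q_n+\fl{ak+G_n(\zeta+\sigma_I^\pm+\Delta q_n-\bar\eta_\TT)}
\]
satisfies $w^\pm_{k+1}=\mathsf S_{\zeta+\sigma_I^\pm}w_k^\pm$. By Proposition \ref{lln} and Lemma \ref{green},
\begin{equation}\label{wlim}
n^{-2}w^\pm_{\fl{n^2t}}(\fl{n\,\cdot})\to q+at+G\bigl(\varrho_c+F_I^\pm-\varrho(a)\bigr)
\end{equation}
uniformly, in probability. Along a further subsequence, \eqref{wlim} and $\zeta\wto\varrho_c$ hold almost surely, for all rational $I$ and for countable dense sets of $a$ and $q$. We fix such a realization.

\emph{Step 2: compactness.} Fix $x\in V$, and put $M=\max_{k\le n^2T}|\sigma_k(x)|$ and $y_k=\zeta(x)+\Delta u_k(x)$. If $y_k\ge2d+M$, then $x$ topples and $y_{k+1}\le y_k$. If $y_k<2d-M$, then $x$ does not topple and $y_{k+1}\ge y_k$. In all cases $|y_{k+1}-y_k|\le2d$. Thus $-M\le y_k\le4d+M$, and $\|\Delta u_k\|_p$ is bounded by (i).

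Also $0\le u_{k+1}-u_k\le1$. By Lemma \ref{green}, the rescaled functions $u$ are relatively compact for uniform convergence. Let $U$ be a limit point. Then $U(0)=0$ and $A:=\partial_tU\in[0,1]$. By elliptic regularity, $U(t)$ is bounded in $W^{2,p}\cap H_0^1$. Along the corresponding subsequence, for all $t$,
\[
\eta_{\fl{n^2t}}\wto X(t):=\varrho_c+F(t)+\Delta U(t).
\]

During the time steps belonging to $I$ we have $\mathsf S_{\zeta+\sigma_I^-}u_k\le u_{k+1}\le\mathsf S_{\zeta+\sigma_I^+}u_k$. Put
\[
Y^\pm=U-at-G\bigl(\varrho_c+F_I^\pm-\varrho(a)\bigr).
\]
Let $Q=[s,t]\times\overline B$ with $[s,t]\subset I$ and $B\subset\OO$ open, and let $\partial_*Q$ be its parabolic boundary. The comparison principle and \eqref{wlim} yield
\begin{equation}\label{mp}
\max_Q(Y^+-q)=\max_{\partial_*Q}(Y^+-q),\qquad\min_Q(Y^--q)=\min_{\partial_*Q}(Y^--q).
\end{equation}
By density this holds for all harmonic polynomials $q$ of degree at most two.

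\emph{Step 3: identification.} Almost every $(t_0,\xi_0)\in I\times\OO$ is an $L^p$-Lebesgue point of $\partial_tY^+$ and $\nabla^2Y^+$ for the cylinders $Q_r=[t_0-r^2,t_0]\times\overline B_r(\xi_0)$. Let $b$ and $c$ be the values of $\partial_tY^+$ and $\Delta Y^+$ at such a point.

Since $p>(d+2)/2$, the space $W_p^{2,1}$ of the unit cylinder embeds compactly into the continuous functions. Hence the uniform distance from a function to the affine functions of $\xi$ is controlled by the $L^p$-norms of its time derivative and its Hessian. We rescale this inequality, and absorb the traceless part of the Hessian into a harmonic polynomial $q^r$ of degree at most two. This gives
\[
Y^+-q^r=b(t-t_0)+\frac c{2d}|\xi-\xi_0|^2+o(r^2)\qquad\text{uniformly on }Q_r .
\]
If $b>0$ and $c<0$, this contradicts \eqref{mp} for small $r$. In the same way, $\partial_tY^-<0$ and $\Delta Y^->0$ hold together only on a null set.

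Now $\partial_tY^\pm=A-a$ and $\Delta Y^\pm=X+F_I^\pm-F-\varrho(a)$. With $\omega_I=F_I^+-F_I^-$ we conclude that, a.e.\ in $I\times\OO$,
\[
A>a\ \Longrightarrow\ X\ge\varrho(a)-\omega_I,\qquad A<a\ \Longrightarrow\ X\le\varrho(a)+\omega_I .
\]
Divide $[0,T]$ into $m$ equal intervals and let $m\to\infty$. By (iii) the errors $\omega_I$ tend to zero in $L^1((0,T)\times\OO)$, so both implications hold without them. Since $a$ ranges over a dense set, $A\in\Psi(X)$ a.e.

Thus every limit point is the unique solution. The initial subsequence was arbitrary, so convergence in probability follows.
\end{proof}

\begin{Corollary}
Let $x_0,h\in C(\overline\OO)$, and let $W$ be a Wiener process with values in $C(\overline\OO)$, independent of $(\zeta^n)$. The automaton with input \eqref{round}, where $F(t)=x_0-\varrho_c+th+W(t)$, converges to the unique solution of
\[
dX-\Delta\Psi(X)\,dt\ni h\,dt+dW,\qquad X(0)=x_0 .
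\]
\end{Corollary}

\section{Relaxation in finite time}

Put $\lambda(a)=\varrho(a)-\varrho_c$. By \eqref{rho},
\begin{equation}\label{lam}
d\,a\,\PP(L\ge1/a)\le\lambda(a)\le2d\,a\,\PP(L\ge1/a).
\end{equation}
Let $z_d$ be the growth exponent of loop-erased random walk. Then $z_2=5/4$ and $z_3\in(1,5/3]$, with $z_3\approx1.62$ numerically. We set
\[
\beta_1=0,\qquad\beta_2=5/8,\qquad\beta_3=z_3/2 .
\]
The exponent $z_d/2$ was predicted in the physics of sliding charge-density waves, see \cite{NF,NM,FLW}.

\begin{Proposition}\label{expo}
For $d=2,3$ we have $\PP(L\ge m)=m^{1-1/\beta_d+o(1)}$ as $m\to\infty$. As $r\downarrow0$, the elements of $\Psi(\varrho_c+r)$ are
\[
r^{\beta_d+o(1)}\quad(d\le3),\qquad r\,(\log\tfrac1r)^{1/3+o(1)}\quad(d=4),\qquad\text{of order }r\quad(d\ge5).
\]
\end{Proposition}

\begin{proof}
By \eqref{lam} we only need the tail of $L$. For $d=1$ we have $L=2$. For $d\ge5$ the forest is disconnected \cite{Pem}, so $\PP(L=\infty)>0$. For $d=4$ the tail is $(\log m)^{-1/3+o(1)}$ by \cite{Law}; see also \cite[Section 1]{HS}.

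Let $d=2,3$ and $z=z_d$. Let $\gamma$ be the infinite loop-erased walk from $0$, and $S$ an independent simple random walk from $0$. Let $M_r$ and $T_r$ be their exit times from the ball $B_r$. We use two known estimates (\cite{Mas,BM} for $d=2$, and \cite[Sections 6--8]{Shi} for $d=3$):
\begin{enumerate}
\item[(a)] the event $E_r=\{S[1,T_r]\cap\gamma[0,M_r]=\emptyset\}$ has probability $r^{z-2+o(1)}$;
\item[(b)] for $\delta>0$, the probability that $M_r\notin(r^{z-\delta},r^{z+\delta})$ decays faster than any power of $r$.
\end{enumerate}
By Wilson's algorithm \cite{BLPS}, we may take $\gamma$ as the forest path from $0$ to infinity. The path from the neighbour $y=S(1)$ to $\gamma$ is then the loop-erasure of $S[1,\cdot\,]$, stopped on hitting $\gamma$. Write $L=i+j+1$, where $i$ and $j$ are the distances from $0$ and $y$ to the meeting point. By symmetry, $i$ and $j$ have the same law.

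Suppose that $j\ge r^{z+\delta}$, and apply (b) to the forest path from $y$ to infinity. Up to a negligible event, $S$ leaves $B_{r-1}$ before hitting $\gamma$. Hence $\PP(L\ge2r^{z+\delta}+1)\le r^{z-2+o(1)}$.

Conversely, fix a large $K$ and condition on $\gamma$ and $S[0,T_{Kr}]$. The probability that $S$ then returns to $B_{r+1}$ without first hitting $\gamma$ is at most $1/2$. For $d=3$ this follows from transience. For $d=2$ it holds because, in each dyadic annulus, $S$ surrounds the origin with probability bounded below. Thus $\PP(i>M_r)\ge\frac12\PP(E_{Kr})$, and (b) gives $\PP(L\ge r^{z-\delta})\ge r^{z-2+o(1)}$. Now let $\delta\to0$.
\end{proof}

\begin{Theorem}\label{ext}
Let $x_0\in C(\overline\OO)$ with $x_0\ge\varrho_c$ and $x_0\not\equiv\varrho_c$. Let $X$ be the limit in Theorem \ref{hydro} for $F\equiv x_0-\varrho_c$, and put
\[
\tau=\inf\{t\ge0:\ X(t)\equiv\varrho_c\}.
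\]
Then $X(t)\to\varrho_c$ in distributions as $t\to\infty$, and $X(t)\equiv\varrho_c$ for $t\ge\tau$. Moreover,
\[
\tau<\infty\quad\text{if and only if}\quad d\le3 .
\]
If $d\le3$ and $x_0\equiv\varrho_c+\varepsilon$, then $\tau=\varepsilon^{1-\beta_d+o(1)}$ as $\varepsilon\downarrow0$.
\end{Theorem}

\begin{proof}
The dichotomy reflects the extinction criterion $\int_0dr/\Psi(\varrho_c+r)<\infty$ of \cite{DD}. We argue directly. The function
\[
Z(t)=G(X(t)-\varrho_c)=G(x_0-\varrho_c)-U(t)
\]
is continuous and nonincreasing in $t$. Take the time-independent input \eqref{round}, so that $F_I^\pm=F$. By \eqref{mp}, $Z+at-\lambda(a)\varphi-q$ satisfies the maximum and minimum principles. This holds for every irrational $a\in(0,1)$, since any given $a$ may be included in the countable set of Step 1.

Letting $a\to0$, we get the minimum principle for $Z-q$. Now $Z(0)$ is superharmonic and $Z$ is nonincreasing in time. So on every ball, $Z(t)-q$ attains its minimum on the boundary. As in Step 3, this gives $\Delta Z(t)\le0$. Hence $X\ge\varrho_c$ and $Z\ge0$. In particular, $Z$ remains zero once it vanishes.

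\emph{Upper bound.} Suppose that $Z(s)\le c$ for a constant $c\ge0$. The maximum principle on $[s,t]\times\overline\OO$ gives
\[
Z(t)\le\lambda(a)\varphi+(c-a(t-s))^+ .
\]
We apply this successively with $a_j=2^{-j}a_0$, where $a_0\in(0,1)$ is irrational. Put $\varepsilon=\max(x_0-\varrho_c)$. The bound $Z\le\lambda(a_0)\varphi$ holds after time $\varepsilon\max\varphi/a_0$. Passing from $\lambda(a_j)\varphi$ to $\lambda(a_{j+1})\varphi$ takes time at most $\lambda(a_j)\max\varphi/a_{j+1}$. Hence $Z(t)\to0$ uniformly, and by \eqref{lam}
\[
\tau\le C\Bigl(\frac\varepsilon{a_0}+\sum_{j\ge0}\PP(L\ge2^j/a_0)\Bigr).
\]
For $d=1$ the sum vanishes if $a_0<1/2$. For $d=2,3$ it converges by Proposition \ref{expo}, and taking $a_0$ of order $\varepsilon^{\beta_d}$ gives $\tau\le\varepsilon^{1-\beta_d+o(1)}$.

\emph{Lower bound.} Let $e_1>0$ be the first Dirichlet eigenfunction of $-\Delta$, with eigenvalue $\mu_1$ and $\int e_1=1$. Put $m(t)=\int(X(t)-\varrho_c)e_1$, so that $m(0)>0$. Let $\Phi$ be concave on $[0,\infty)$ with $\Psi(\varrho_c+r)\le\Phi(r)$. By Definition \ref{def} and Jensen's inequality,
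\[
m'=-\mu_1\int Ae_1\ge-\mu_1\Phi(m)\qquad\text{a.e.}
\]
For $d\ge4$ we may take $\Phi(r)=Cr\log(e+1/r)$. Since $\int_0dr/\Phi(r)=\infty$, the function $m$ never vanishes. For $d=2,3$ we take $\Phi(r)=C_\delta r^{\beta_d-\delta}$ with small $\delta>0$, and obtain $\tau\ge c_\delta m(0)^{1-\beta_d+\delta}$. For $d=1$ we take $\Phi=1$.
\end{proof}

\begin{Remark}
Theorem \ref{ext} concerns the macroscopic density. For the automaton it implies that the last toppling occurs after time $(\tau-o(1))n^2$ if $d\le3$, and much later than $n^2$ if $d\ge4$. We do not prove a matching upper bound for the last toppling.
\end{Remark}

\section{Random driving and self-organized criticality}

In this section the initial configuration $\eta_0:V\to\Z$ is arbitrary and replaces $\zeta$ in \eqref{btw}, with $\sigma_0=0$. Let $h\in C(\overline\OO)$ be positive in $\OO$. At each step the site $x$ receives an independent Poisson number of grains with mean $\theta_nn^{-2}h(x/n)$, where $\theta_n>0$. The driving does not wait for avalanches to end.

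\begin{Theorem}\label{steady}
Let $\theta_n\to\theta\ge0$, and assume that $A_\infty:=\theta\,Gh$ satisfies $\max A_\infty<1$. Then for all $\psi\in C_c^\infty(\OO)$ and $\varepsilon>0$,
\[
\lim_{n\to\infty}\limsup_{k\to\infty}\PP\Bigl(\Bigl|n^{-d}\sum_x\eta_k(x)\psi(x/n)-\int_\OO\varrho(A_\infty)\psi\Bigr|>\varepsilon\Bigr)=0 .
\]
In particular, for $d\ge2$ the long-time density is $\varrho_c$ if and only if $\theta=0$.
\end{Theorem}

\begin{proof}
The class of $\eta_k$ is a random walk on a finite group, and its step law has full support. So it converges to the uniform law. After a restart at a late time, and a change on an event of probability at most $1/n$, we may assume that $\eta_0$ is independent of the input and has uniform class. Below, ``with high probability'' refers to the iterated limit in the statement.

Let $\zeta_k$ be the recurrent configuration in the class of $\eta_k$, and call the integer-valued function $\ell_k=G_n(\eta_k-\zeta_k)$ the \emph{lag}. Put $X_\infty=\varrho(A_\infty)$ and $Z_\infty=G(X_\infty-\varrho_c)$. Since $\zeta_k\wto\varrho_c$, it suffices to show that $n^{-2}\ell_k(\fl{n\,\cdot})\to Z_\infty$ in $L^2(\OO)$, in probability.

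\emph{Step 1: bounds on the lag.} For large $k$ we have $\eta_0+\sigma_k\ge2d$, so $w=G_n(\eta_0+\sigma_k-\zeta_k)\ge0$. Also $\mathsf S_{\eta_0+\sigma_j}w=w$ for all $j\le k$. By comparison, $\ell_k=w-u_k\ge0$.

For an upper bound we use the queueing argument of Loynes \cite{Loy}. Fix $\delta>0$ and numbers $\alpha:=\max A_\infty<b<a<1$ with $a$ irrational, and put $J=\fl{\delta n^2}$. Let $\bar\eta_k$ be the function $\bar\eta_\TT$ belonging to the class of $\eta_k$. Put $g_k=G_n(\eta_k-\bar\eta_k)$ and $Y_m=\max g_{mJ}$.

The input is nonnegative. So for $k\le J$ the function $u_k$ lies above the wave $\fl{ak+g_0}-\lceil\max(Y_0,aJ)\rceil$. This gives $u_J\ge g_0-(Y_0-aJ)^+-2$. Moreover, $g_J=g_0-u_J+G_n(\sigma_J+\bar\eta_0-\bar\eta_J)$. The same argument in each block of $J$ steps yields
\begin{gather*}
Y_m\le(Y_{m-1}-aJ)^++R_m,\\
R_m:=2+\max G_n\bigl(\sigma_{mJ}-\sigma_{(m-1)J}+\bar\eta_{(m-1)J}-\bar\eta_{mJ}\bigr).
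\end{gather*}
The sequence $(R_m)$ is stationary. By Proposition \ref{lln} and Lemma \ref{green}, $R_1/J\to\alpha$ in probability. It is bounded in $L^2(\PP)$, so it also converges in $L^1(\PP)$.

By the maximal ergodic inequality, with probability at least $1-\E|R_1/J-\alpha|/(b-\alpha)$ we have
\[
R_j+\dots+R_m\le(m-j+1)bJ\qquad\text{for all }1\le j\le m .
\]
On this event the recursion gives $Y_m\le\max(Y_0-m(a-b)J,\ J)$. The blocks may start at any residue modulo $J$, so $\max g_k\le J$ with high probability. Since $\ell_k=g_k+G_n(\bar\eta_k-\zeta_k)$, we obtain
\begin{equation}\label{lag}
0\le n^{-2}\ell_k(x)\le\lambda(a)\varphi(x/n)+2\delta\quad\text{on }V,\qquad\text{with high probability}.
\end{equation}
If $\theta=0$, we let $a,\delta\to0$ and the proof is complete. Now let $\theta>0$.

\emph{Step 2: comparison with two solutions of \eqref{spde}.} Consider two systems in the same class with the same input. A bound $\ell\le\ell'+j$, with an integer $j\ge0$, is preserved in time. Indeed, $u_k-\ell_0$ and $u'_k-\ell'_0$ satisfy the same recursion, and their difference is $\ell_k'-\ell_k$.

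Fix $t>0$. At time $k-\fl{n^2t}$ we start two further systems in the current class. The first starts from the recurrent configuration and has lag $0$. The second starts from a recurrent configuration plus $2d$ grains per site, and has lag $n^2(2d\varphi+o(1))$. Both recurrent configurations are uniform and independent of the future input, so Theorem \ref{hydro} applies to each system.

Let $X^0$ and $X^1$ be the solutions for $F(t)=t\theta h$ and $F(t)=2d+t\theta h$, and put $Z^i=G(X^i-\varrho_c)$. Since $\lambda(a)\le2d$, \eqref{lag} and Lemma \ref{green} show that, for any fixed $t,t'>0$, with high probability
\begin{equation}\label{sand}
Z^0(t)-\delta\le n^{-2}\ell_k(\fl{n\,\cdot})\le Z^1(t')+3\delta .
\end{equation}

\emph{Step 3: large times.} Let $X$ be $X^0$ or $X^1$, with corresponding $Z$ and $A$. Then $\partial_tZ=A_\infty-A$. As in \eqref{energy}, $Z(t)-Z_\infty$ is bounded in $H_0^1$ and
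\[
\int_0^\infty\!\!\int_\OO(X-X_\infty)(A-A_\infty)<\infty ,
\]
with a nonnegative integrand. Choose $t_j\to\infty$ such that $A(t_j)\in\Psi(X(t_j))$ a.e.\ and the inner integral tends to zero.

Since $\Delta A_\infty<0$, the level sets of $A_\infty$ are null. So $\varrho$ is continuous at $A_\infty(\xi)$ for a.e.\ $\xi$, and therefore $X(t_j)\to X_\infty$ in measure. Where $X\notin[\varrho_c,\varrho_c+2d]$ we have $A\in\{0,1\}$, so there $|A-A_\infty|$ is bounded below on compact subsets of $\OO$. Hence $X(t_j)\to X_\infty$ in $L^1_{\rm loc}(\OO)$. By Rellich's theorem, $Z(t_j)\to Z_\infty$ in $L^2(\OO)$.

Choosing $t,t'$ in \eqref{sand} along these sequences and letting $\delta\to0$ proves the convergence. The last assertion follows from \eqref{lam}, since $L$ is unbounded for $d\ge2$.
\end{proof}

\begin{Remark}
The threshold $1$ is sharp. If $\max A_\infty>1$, then $u_k\le k$ implies that, for large $n$, the maximum of $G_n\eta_k=G_n(\eta_0+\sigma_k)-u_k$ grows linearly in $k$. Mass then accumulates without bound.
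\end{Remark}

\begin{thebibliography}{99}

\bibitem{BCFV} F. Bagnoli, F. Cecconi, A. Flammini, A. Vespignani, \emph{Short-period attractors and non-ergodic behavior in the deterministic fixed-energy sandpile model}, Europhys. Lett. 63 (2003).

\bibitem{BTW} P. Bak, C. Tang, K. Wiesenfeld, \emph{Self-organized criticality: an explanation of the $1/f$ noise}, Phys. Rev. Lett. 59 (1987).

\bibitem{BGN} \v L. Ba\v nas, B. Gess, M. Neu\ss, \emph{Stochastic partial differential equations arising in self-organized criticality}, arXiv:2104.13336.

\bibitem{BJ} P. B\'antay, I. M. J\'anosi, \emph{Self-organization and anomalous diffusion}, Physica A 185 (1992).

\bibitem{BBDR} V. Barbu, Ph. Blanchard, G. Da Prato, M. R\"ockner, \emph{Self-organized criticality via stochastic partial differential equations}, arXiv preprint (2008).

\bibitem{BM} M. T. Barlow, R. Masson, \emph{Exponential tail bounds for loop-erased random walk in two dimensions}, Ann. Probab. 38 (2010).

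\bibitem{BLPS} I. Benjamini, R. Lyons, Y. Peres, O. Schramm, \emph{Uniform spanning forests}, Ann. Probab. 29 (2001).

\bibitem{BR} A. Bou-Rabee, \emph{Convergence of the random Abelian sandpile}, Ann. Probab. 49 (2021).

\bibitem{CCGS} J. M. Carlson, J. T. Chayes, E. R. Grannan, G. H. Swindle, \emph{Self-organized criticality and singular diffusion}, Phys. Rev. Lett. 65 (1990).

\bibitem{CGST} J. M. Carlson, E. R. Grannan, G. H. Swindle, J. Tour, \emph{Singular diffusion limits of a class of reversible self-organizing particle systems}, Ann. Probab. 21 (1993).

\bibitem{CS} J. M. Carlson, G. H. Swindle, \emph{Self-organized criticality: sandpiles, singularities, and scaling}, Proc. Natl. Acad. Sci. USA 92 (1995).

\bibitem{DA} L. Dall'Asta, \emph{Exact solution of the one-dimensional deterministic fixed-energy sandpile}, Phys. Rev. Lett. 96 (2006).

\bibitem{Dhar} D. Dhar, \emph{Self-organized critical state of sandpile automaton models}, Phys. Rev. Lett. 64 (1990).

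\bibitem{DD} G. D\'iaz, J. I. D\'iaz, \emph{Finite extinction time for a class of non-linear parabolic equations}, Comm. Partial Differential Equations 4 (1979).

\bibitem{DG} A. D\'iaz-Guilera, \emph{Dynamic renormalization group approach to self-organized critical phenomena}, Europhys. Lett. 26 (1994).

\bibitem{Ev} L. C. Evans, \emph{The perturbed test function method for viscosity solutions of nonlinear PDE}, Proc. Roy. Soc. Edinburgh Sect. A 111 (1989).

\bibitem{FLW} A. A. Fedorenko, P. Le Doussal, K. J. Wiese, \emph{Field theory conjecture for loop-erased random walks}, J. Stat. Phys. 133 (2008).

\bibitem{Gess} B. Gess, \emph{Finite time extinction for stochastic sign fast diffusion and self-organized criticality}, Comm. Math. Phys. 335 (2015).

\bibitem{HS} T. Hutchcroft, P. Sousi, \emph{Logarithmic corrections to scaling in the four-dimensional uniform spanning tree}, Comm. Math. Phys. 401 (2023).

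\bibitem{KW} R. Kenyon, D. B. Wilson, \emph{Spanning trees of graphs on surfaces and the intensity of loop-erased random walk on planar graphs}, J. Amer. Math. Soc. 28 (2015).

\bibitem{Law} G. F. Lawler, \emph{The logarithmic correction for loop-erased walk in four dimensions}, J. Fourier Anal. Appl., special issue (1995).

\bibitem{LL} G. F. Lawler, V. Limic, \emph{Random Walk: A Modern Introduction}, Cambridge University Press, 2010.

\bibitem{Lev} L. Levine, \emph{Parallel chip-firing on the complete graph: devil's staircase and Poincar\'e rotation number}, Ergodic Theory Dynam. Systems 31 (2011).

\bibitem{LP} L. Levine, Y. Peres, \emph{The looping constant of $\Z^d$}, Random Structures Algorithms 45 (2014).

\bibitem{Loy} R. M. Loynes, \emph{The stability of a queue with non-independent inter-arrival and service times}, Proc. Cambridge Philos. Soc. 58 (1962).

\bibitem{MD} S. N. Majumdar, D. Dhar, \emph{Equivalence between the Abelian sandpile model and the $q\to0$ limit of the Potts model}, Physica A 185 (1992).

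\bibitem{Mas} R. Masson, \emph{The growth exponent for planar loop-erased random walk}, Electron. J. Probab. 14 (2009).

\bibitem{Mid} A. A. Middleton, \emph{Asymptotic uniqueness of the sliding state for charge-density waves}, Phys. Rev. Lett. 68 (1992).

\bibitem{NF} O. Narayan, D. S. Fisher, \emph{Critical behavior of sliding charge-density waves in $4-\epsilon$ dimensions}, Phys. Rev. B 46 (1992).

\bibitem{NM} O. Narayan, A. A. Middleton, \emph{Avalanches and the renormalization group for pinned charge-density waves}, Phys. Rev. B 49 (1994).

\bibitem{PS} W. Pegden, C. K. Smart, \emph{Convergence of the Abelian sandpile}, Duke Math. J. 162 (2013).

\bibitem{Pem} R. Pemantle, \emph{Choosing a spanning tree for the integer lattice uniformly}, Ann. Probab. 19 (1991).

\bibitem{PPR} V. S. Poghosyan, V. B. Priezzhev, P. Ruelle, \emph{Return probability for the loop-erased random walk and mean height in the Abelian sandpile model: a proof}, J. Stat. Mech. (2011).

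\bibitem{RW} M. R\"ockner, F.-Y. Wang, \emph{General extinction results for stochastic partial differential equations and applications}, J. Lond. Math. Soc. 87 (2013).

\bibitem{Shi} D. Shiraishi, \emph{Growth exponent for loop-erased random walk in three dimensions}, Ann. Probab. 46 (2018).

\end{thebibliography}

\end{document}
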